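\documentclass[11pt,oneside,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptions}{Assumptions}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\br}{\operatorname{br}}
\newcommand{\ov}{\operatorname{ov}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\one}{\boldsymbol 1}

\begin{document}

\title{\bf\large\uppercase{Locality of the synchronization threshold and of the spin glass transition on tree-like graphs}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $\mathbb Z_2$-synchronization, or equivalently the random-bond Ising model on the Nishimori line, and the Edwards--Anderson spin glass on deterministic sparse graphs that converge locally to a tree. The limiting tree is arbitrary and no rate of convergence is assumed. We prove that the mutual information of the synchronization problem is determined by the tree. We also prove that the free energy of the spin glass departs from its paramagnetic value exactly at the Kesten--Stigum point of the tree. If large sets of vertices expand, then the same point is the threshold for weak recovery, and, outside a countable set of noise levels, the best possible accuracy converges to that of reconstruction on the tree. Results of this kind were known for random graphs. Whether the free energy of the spin glass is local below the critical temperature remains open.
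\end{abstract}

\section{Introduction}

This article locates the phase transitions of two frustrated Ising models on general locally tree-like graphs. The first is the posterior distribution in $\mathbb Z_2$-synchronization, where hidden signs on the vertices are to be inferred from noisy measurements of their products along edges. The second is the spin glass with independent symmetric couplings. In both cases we show that the critical point can be read off from the limiting tree.

For models without frustration, such locality is well understood. The free energy of the ferromagnetic Ising model is local on tree-like graphs \cite{DM,DMS}. On expanders, so are its magnetization \cite{MMS,BD} and the giant component of Bernoulli percolation \cite{BNP,ABS}. The proofs use correlation inequalities or monotonicity, which are not available once the couplings take both signs.

The frustrated models have instead been analysed on \emph{random} graphs. We refer to \cite{Mas,MNS,SKLZ} for the recovery threshold in block models and their censored version, to \cite{CKPZ,ACGP,YP} for the mutual information and the optimal accuracy, and to \cite{GT,CEJKK} for the spin glass transition. The free energy of diluted spin glasses on random graphs has recently been identified at all temperatures \cite{OAI,Pan}. These results use the randomness of the graph, through interpolation, moment computations or the exchangeability of vertices. On a general graph, a comparison with percolation shows that recovery is impossible when the noise is strong \cite{AB,PW}, and on grids recovery is known to be possible when it is weak \cite{AMMSS}. Free energy formulas have been transferred to deterministic graphs at high temperature, under a spectral condition \cite{MR}, and in the limit of large dimension (see \cite{EAD} and the references there). To our knowledge, it has been open whether either transition takes place at the tree threshold on every tree-like expander, even for $3$-regular expanders of diverging girth.

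Let $G_n=(V_n,E_n)$, $n\ge1$, be finite simple graphs with $N_n\coloneqq|V_n|\to\infty$. Each of our results uses some of the following conditions.

\begin{assumptions}
\begin{align}
&\bullet\ \parbox[t]{11.8cm}{$G_n$, rooted at a uniform vertex, converges locally in distribution to a random locally finite rooted tree $(T,o)$;}\label{A1}\\
&\bullet\ \parbox[t]{11.8cm}{the degree of a uniform vertex of $G_n$ is uniformly integrable in $n$;}\label{A2}\\
&\bullet\ \parbox[t]{11.8cm}{for every $\eta>0$ there is $c>0$ such that, for $n$ large, at least $cN_n$ edges leave each $A\subseteq V_n$ with $\eta N_n\le|A|\le N_n/2$.}\label{A3}
\end{align}
\end{assumptions}

\noindent All three hold for $d$-regular expanders whose girth tends to infinity, however slowly. We write $b\in[1,\infty]$ for the essential supremum of the branching number of $T$ (see Section~\ref{ss:trees}). In the $d$-regular case $b=d-1$.

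The synchronization model is specified by a probability measure $\nu$ on $[0,1)$. The labels $(\sigma_x)_{x\in V_n}$ are independent uniform signs. Independently of them and of the other edges, each edge $e=xy$ receives a reliability $\theta_e$ with law $\nu$ and a sign $\xi_e$ with $\E[\xi_e\mid\theta_e]=\theta_e$. One observes
\begin{equation}\label{model}
Y_e\coloneqq\theta_e\xi_e\sigma_x\sigma_y,\qquad\text{and we set}\quad p\coloneqq\int\theta^2\,d\nu(\theta).
\end{equation}
This covers both random sign flips and additive Gaussian noise. Given $Y$, a configuration $\tau$ has posterior probability proportional to $\prod_{e=xy}(1+Y_e\tau_x\tau_y)$. The best possible accuracy is
\begin{equation}\label{ov}
\ov_n\coloneqq\sup_{\hat\sigma}\ \E\,\Big|\frac1{N_n}\sum_{x\in V_n}\hat\sigma_x(Y)\sigma_x\Big|,
\end{equation}
where the supremum runs over estimators with values in $\{\pm1\}^{V_n}$. It does not change if randomized estimators are allowed. On $T$, let $m_o$ be the limit, as $r\to\infty$, of the conditional mean of $\sigma_o$ given $Y$ and the labels at distance $r$ from $o$.

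We prove three statements. The first (Theorem~\ref{t:entropy}) is that
\begin{equation}\label{main1}
\parbox{12cm}{under \eqref{A1}, the mutual information $I(\sigma;Y)/N_n$ converges to an explicit limit that depends only on $\nu$ and the law of $T$.}
\end{equation}
The second (Theorem~\ref{t:glass}) concerns the spin glass with i.i.d.\ symmetric integrable couplings $J_e$ at inverse temperature $\beta$:
\begin{equation}\label{main2}
\parbox{12cm}{under \eqref{A1} and \eqref{A2}, the free energy converges to its paramagnetic value if and only if $b\,\E\tanh^2(\beta J_e)\le1$.}
\end{equation}
This is the critical point found for the Bethe lattice in \cite{CCST}. The third (Theorem~\ref{t:recovery}) is that
\begin{equation}\label{main3}
\parbox{12cm}{under \eqref{A1}--\eqref{A3}, and if $\nu(\{0\})=0$, the accuracy $\ov_n$ tends to zero when $pb<1$ and stays bounded away from zero when $pb>1$. For all but countably many noise levels it converges to $\E|m_o|$.}
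\end{equation}
Since $1/b$ is the percolation threshold of $T$ \cite{Lyo}, the threshold given by the bound of \cite{AB,PW} is therefore attained on all these graphs. For $d$-regular graphs and sign-flip noise there are no exceptional noise levels (Remark~\ref{r:regular}).

The difficulty behind \eqref{main2} and \eqref{main3} is that neither transition can be seen locally. On a tree the signs of the $Y_e$ are independent and uniform at every noise level, so all evidence of order comes from long cycles, about which we assume nothing. We deal with this by revealing each label with a small probability $\varepsilon$, which makes the posterior local, and then removing the revealed labels again.

The first step follows Yu and Polyanskiy \cite{YP}. Starting from the stringy tree lemma of Evans, Kenyon, Peres and Schulman \cite{EKPS}, they showed that belief propagation contracts a suitable distance between channels. We use their idea to obtain a bound that is uniform over all trees (Proposition~\ref{p:boundary}). Statement \eqref{main1} follows from it by integrating over $\varepsilon$, as was done for block models in \cite{ACGP}.

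The second step is where the randomness of the graph has to be replaced. It rests on the fact that the revealed labels carry at most $\varepsilon N_n$ units of information. For \eqref{main2}, this shows that above the threshold the law of $Y$ has relative entropy of order $N_n$ with respect to the law with uniform signs. For \eqref{main3}, we split each observation into a strong and a weak part. The chain rule shows that the revealed labels hardly help to predict the weak parts, and hence hardly help to predict $\sigma_x\sigma_y$ when $x$ and $y$ are at bounded distance (Proposition~\ref{p:remove}). The resulting two-point correlations do not decay with the distance, and expansion converts this into global order. Passing from a bound on a free energy to local even correlations is in the spirit of \cite{Leb,MMS}, and the use of sparse revealed labels as a perturbation goes back to \cite{Mon}.

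Section~\ref{s:notation} fixes the notation and gathers what we need about binary channels and trees. Section~\ref{s:local} treats the posterior with revealed labels and proves \eqref{main1}. The spin glass is the subject of Section~\ref{s:glass}, and recovery on expanders that of Section~\ref{s:recovery}.

\section{Notation and useful results}\label{s:notation}

The model \eqref{model} makes sense on any locally finite graph. We write $B(x,r)$ for the ball of radius $r$ around $x$ and also for the subgraph it induces. We often write $N$ for $N_n$. For $u,v\in\mathbb R^{V_n}$ we set $(u,v)\coloneqq N^{-1}\sum_xu_xv_x$ and $\|u\|^2\coloneqq(u,u)$.

Assumption \eqref{A1} says that, for every $r\geq1$ and every bounded function $g$ of rooted graphs,
\begin{equation}\label{local}
\frac1N\sum_{x\in V_n}g\big(B(x,r)\big)\longrightarrow\E\,g\big(B(o,r)\big).
\end{equation}
Under \eqref{A2} this extends to functions bounded by a multiple of the degree of the root. Since the size of $B(x,r)$ is tight, \eqref{A1} also implies that
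\begin{equation}\label{far}
N^{-2}\big|\{(x,y)\in V_n^2:y\in B(x,r)\}\big|\longrightarrow0\quad\text{for every }r.
\end{equation}

Entropy $H$, mutual information $I$ and relative entropy $D$ are taken with natural logarithms. Let $\phi$ be a real function on the subsets of a finite set $\mathcal I$, and let $F_s\subseteq\mathcal I$ contain each element independently with probability $s$. Differentiating the polynomial $s\mapsto\E\phi(F_s)$ gives
\begin{equation}\label{russo}
\phi(\mathcal I)-\phi(\emptyset)=\int_0^1\sum_{i\in\mathcal I}\E\big[\phi(F_s\cup\{i\})-\phi(F_s\setminus\{i\})\big]\,ds.
\end{equation}

\subsection{Some properties of binary channels}

For random variables $a,a'$ with values in $[0,1]$, write $a\preceq a'$ if $\E g(a)\le\E g(a')$ for all continuous, convex, non-decreasing $g:[0,1]\to\mathbb R$. For independent $a,c$ with values in $[0,1]$, let $a\circledast c$ be a random variable which, given $a$ and $c$, equals
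\begin{equation}\label{star}
\frac{a+c}{1+ac}\ \text{ with probability }\frac{1+ac}2,\qquad\frac{|a-c|}{1-ac}\ \text{ with probability }\frac{1-ac}2.
\end{equation}

This operation describes how evidence is combined. Suppose two observations of a uniform sign are conditionally independent and have posterior means $m_1,m_2$, whose absolute values are independent of that sign. By Bayes' rule the joint posterior mean is $(m_1+m_2)/(1+m_1m_2)$, and its absolute value has the law of $|m_1|\circledast|m_2|$. In particular $\circledast$ is commutative and associative in law. Part (ii) of the next lemma is the basic step of the stringy tree lemma of \cite{EKPS}.

\begin{lemma}\label{l:channels}
Let $c$ be independent of $a$ and $a'$, and let $\varphi\in[0,1]$. Then
\begin{itemize}
\item[\textup{(i)}] $a\preceq a'$ implies $ac\preceq a'c$ and $a\circledast c\preceq a'\circledast c$;
\item[\textup{(ii)}] $\varphi\,(a\circledast c)\preceq(\varphi a)\circledast(\varphi c)$;
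\item[\textup{(iii)}] $\E a^2\le\E(a\circledast c)^2\le\E a^2+\E c^2$.
\end{itemize}
\end{lemma}

\begin{proof}
The first claim of (i) follows by conditioning on $c$. For the second, put $G(u)\coloneqq g(|u|)$, which is convex on $[-1,1]$. For fixed $c$ the function
\[
a\mapsto\frac{1+ac}2\,G\Big(\frac{a+c}{1+ac}\Big)+\frac{1-ac}2\,G\Big(\frac{a-c}{1-ac}\Big)
\]
is continuous and even. It is convex because $(s,t)\mapsto tG(s/t)$ is convex. Hence it is non-decreasing on $[0,1]$, and (i) follows.

For (ii) we may take $a$ and $c$ deterministic. Both sides have mean $\varphi\max(a,c)$. The right side takes its values at the endpoints of the interval
\[
\Big[\frac{\varphi|a-c|}{1-\varphi^2ac},\ \frac{\varphi(a+c)}{1+\varphi^2ac}\Big],
\]
and the left side takes its values inside it. (The case $\varphi=1$ is trivial.) Bounding $g$ by its chord over this interval proves (ii).

The first inequality of (iii) follows from (i), since $0\preceq c$ and $a\circledast0=a$. For the second, when $ac<1$ the conditional second moment of \eqref{star} is $(a^2+c^2-2a^2c^2)/(1-a^2c^2)\le a^2+c^2$. When $ac=1$ it equals $1$.
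\end{proof}

\subsection{Local estimators and reconstruction on trees}\label{ss:trees}

For $\varepsilon\in[0,1)$, let $S$ contain each vertex independently with probability $\varepsilon$, independently of everything else. We call $\sigma_S$ the revealed labels. Let $\mathcal B_{x,r}$ be the $\sigma$-field generated by the $Y_e$ for edges of $B(x,r)$, by $S\cap B(x,r)$, and by the labels on that set. For $r\ge1$ define the free and the wired estimator
\begin{equation}\label{fw}
f_x^{r,\varepsilon}\coloneqq\E[\sigma_x\mid\mathcal B_{x,r}],\qquad
w_x^{r,\varepsilon}\coloneqq\E\big[\sigma_x\mid\mathcal B_{x,r},\sigma_{B(x,r)\setminus B(x,r-1)}\big].
\end{equation}
Their laws depend only on $B(x,r)$, and estimators belonging to disjoint balls are independent. The posterior is a Markov random field, so
\begin{equation}\label{markov}
w_x^{r,\varepsilon}=\E\big[\sigma_x\mid Y,S,\sigma_S,(\sigma_z)_{z\notin B(x,r-1)}\big].
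\end{equation}

Now fix a rooted tree $(\mathsf t,o)$. By \eqref{markov}, $(w_o^{r,0})_r$ is a backward martingale. We denote its limit by $m_o$ and set
\[
q(\mathsf t)\coloneqq\E m_o^2=\inf_r\E(w_o^{r,0})^2 .
\]
On a tree the estimators \eqref{fw} can be computed recursively. For $x\in B(o,r)$, let $a_x$ be the absolute value of the posterior mean of $\sigma_x$ given only the data in the subtree below $x$, cut at level $r$. At level $r$ one has $a_x=\one_{\{x\in S\}}$ for the free estimator and $a_x=1$ for the wired one. If $x$ is at a smaller level and has children $y_1,\dots,y_k$, then in law
\begin{equation}\label{recursion}
a_x=\begin{cases}1&\text{with probability }\varepsilon,\\(\theta_1a_{y_1})\circledast\dots\circledast(\theta_ka_{y_k})&\text{with probability }1-\varepsilon.\end{cases}
\end{equation}
Here all variables on the right are independent, the $\theta_i$ have law $\nu$, and an empty product is $0$.

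Write $|v|$ for the level of $v$. The branching number $\br(\mathsf t)$ is the supremum of those $\lambda\ge1$ for which $\inf_\Pi\sum_{v\in\Pi}\lambda^{-|v|}>0$, where $\Pi$ ranges over finite vertex sets separating $o$ from infinity. We put $\br(\mathsf t)=1$ for finite trees. Parts (i) and (ii) below are the reconstruction threshold of \cite{EKPS}; we include the short proof because our reliabilities are random.

\begin{proposition}\label{p:tree}
\textup{(i)} If $p\br(\mathsf t)<1$, then $q(\mathsf t)=0$.

\textup{(ii)} If $p\br(\mathsf t)>1$, then $q(\mathsf t)>0$.

\textup{(iii)} If $q(\mathsf t)>0$, then $\mathsf t$ has an edge $xy$ with $q(\mathsf t_{x\to y})\,q(\mathsf t_{y\to x})>0$, where $\mathsf t_{x\to y}$ is the component of $x$ after deleting $xy$, rooted at $x$.
\end{proposition}

\begin{proof}
Let $q_x$ be the value of $q$ for the subtree below $x$. By \eqref{recursion} and Lemma~\ref{l:channels}(iii),
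\begin{equation}\label{qrec}
p\max_{y\text{ child of }x}q_y\le q_x\le p\sum_{y\text{ child of }x}q_y.
\end{equation}
Finite trees have $q=0$. Iteration therefore gives $q_o\le\sum_{v\in\Pi}p^{|v|}$ for every $\Pi$, and (i) follows.

For (ii), choose $\lambda$ with $1/p<\lambda<\br(\mathsf t)$. By the max-flow min-cut theorem (see \cite{Lyo}) there is a unit flow $\psi$ from $o$ to infinity with $\psi(v)\le C\lambda^{-|v|}$. Put
\[
X\coloneqq\sum_{|v|=r}\psi(v)\,\sigma_v\prod_{e\in[o,v]}\frac{Y_e}p .
\]
Since $\E[Y_{xy}\mid\sigma]=p\sigma_x\sigma_y$ and $\E Y_e^2=p$, we have $\E[X\sigma_o]=1$ and
\[
\E X^2=\sum_{|v|=|v'|=r}\psi(v)\psi(v')p^{-|v\wedge v'|}\le\sum_{k\ge0}p^{-k}\sum_{|u|=k}\psi(u)^2\le C\sum_{k\ge0}(p\lambda)^{-k}.
\]
By the Cauchy--Schwarz inequality $\E(w_o^{r,0})^2\ge1/\E X^2$, which is bounded below uniformly in $r$.

For (iii), call $x$ active if $q_x>0$. If no vertex had two active children, \eqref{qrec} would give $q_o\le p^k$ for all $k$, and so $q_o=0$ because $p<1$. Hence some $x$ has two active children $y,y'$. Then $q(\mathsf t_{y\to x})=q_y>0$, and $q(\mathsf t_{x\to y})\ge pq_{y'}>0$ by \eqref{qrec} applied to that tree.
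\end{proof}

\section{The local picture of the posterior}\label{s:local}

We show here that an arbitrarily small density of revealed labels makes the posterior local, and we deduce \eqref{main1}. On $T$, let $m_o^\varepsilon$ be the limit of the martingale $(f_o^{r,\varepsilon})_r$. Let $h(m)$ be the entropy of a sign with mean $m$.

\begin{theorem}\label{t:entropy}
Assume \eqref{A1}. Then
\begin{equation}\label{entropy}
\lim_{n\to\infty}\frac{I(\sigma;Y)}{N_n}=\log2-\int_0^1\frac{\E\,h(m_o^\varepsilon)}{1-\varepsilon}\,d\varepsilon .
\end{equation}
\end{theorem}

The true posterior mean uses more information than the free estimator and less than the wired one. The task is therefore to show that these two are close.

\subsection{Irrelevance of the boundary on arbitrary trees}

As in \cite{YP}, we keep track of a factor $\varphi$ by which the wired estimator must be damped to fall below the free one in the order $\preceq$. Lemma~\ref{l:channels}(ii) shows that this factor survives the merging of branches, and each level of revealed labels moves it closer to $1$.

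\begin{proposition}\label{p:boundary}
For every locally finite rooted tree, every $\nu$, and all $\varepsilon\in(0,1)$ and $r\ge1$,
\begin{equation}\label{boundary}
\E\big(w_o^{r,\varepsilon}-f_o^{r,\varepsilon}\big)^2=\E(w_o^{r,\varepsilon})^2-\E(f_o^{r,\varepsilon})^2\le2(1-\varepsilon)^{r+1}.
\end{equation}
\end{proposition}

\begin{proof}
Let $a_x$ and $a_x'$ be the variables of \eqref{recursion} for the wired and the free estimator, respectively. Put $\varphi_j\coloneqq1-(1-\varepsilon)^{j+1}$. We claim that
\begin{equation}\label{claim}
\varphi_j\,a_x\preceq a_x'\qquad\text{whenever }|x|=r-j.
\end{equation}
For $j=0$ this reads $g(\varepsilon)\le\varepsilon g(1)+(1-\varepsilon)g(0)$, which holds by convexity.

Let $j\ge1$, assume \eqref{claim} for $j-1$, and write $\varphi=\varphi_{j-1}$ and $\varphi'=\varphi_j$. Let $A$ and $A'$ be the $\circledast$-products in \eqref{recursion} for the wired and the free estimator. Repeated use of Lemma~\ref{l:channels}(i) and (ii) gives
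\begin{equation}\label{merge}
\varphi A\preceq(\varphi\theta_1a_{y_1})\circledast\dots\circledast(\varphi\theta_ka_{y_k})\preceq A'.
\end{equation}
Let $g$ be continuous, convex and non-decreasing, and let $s\ge0$ be a subgradient of $g$ at $\varphi'\in(0,1)$. As $\varphi A\le\varphi'A\le\varphi'$, we have
\[
g(\varphi'A)-g(\varphi A)\le s(\varphi'-\varphi),\qquad g(1)-g(\varphi')\ge s(1-\varphi').
\]
Moreover $(1-\varepsilon)(\varphi'-\varphi)=\varepsilon(1-\varphi')$. It follows that
\[
\varepsilon g(\varphi')+(1-\varepsilon)\E g(\varphi'A)\le\varepsilon g(1)+(1-\varepsilon)\E g(\varphi A)\overset{\eqref{merge}}{\le}\varepsilon g(1)+(1-\varepsilon)\E g(A').
\]
This is \eqref{claim} for $j$.

Taking $j=r$ and $g(u)=u^2$, we get $\E(f_o^{r,\varepsilon})^2\ge\varphi_r^2\,\E(w_o^{r,\varepsilon})^2$. The inequality in \eqref{boundary} follows because $1-\varphi_r^2\le2(1-\varphi_r)$. The equality holds because $f_o^{r,\varepsilon}=\E[w_o^{r,\varepsilon}\mid\mathcal B_{o,r}]$.
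\end{proof}

Revealing labels increases the second moment of a posterior mean. Thus on every tree $\mathsf t$,
\begin{equation}\label{freelower}
\E(f_o^{r,\varepsilon})^2\ge q(\mathsf t)-2(1-\varepsilon)^{r+1}.
\end{equation}

\subsection{Convergence of the mutual information}

\begin{proof}[Proof of Theorem~\ref{t:entropy}]
Let $M_x^\varepsilon\coloneqq\E[\sigma_x\mid Y,S,\sigma_S]$ on $G_n$, and note that $h(M_x^\varepsilon)=0$ when $x\in S$. Applying \eqref{russo} to $\phi(F)=H(\sigma_F\mid Y)$, $F\subseteq V_n$, gives
\begin{equation}\label{chainH}
\frac{H(\sigma\mid Y)}N=\int_0^1\frac1{1-\varepsilon}\,\frac1N\sum_x\E\,h(M_x^\varepsilon)\,d\varepsilon,
\end{equation}
and the integrand is at most $\log2$. By concavity of $h$ and \eqref{markov},
\[
\E\,h(w_x^{r,\varepsilon})\le\E\,h(M_x^\varepsilon)\le\E\,h(f_x^{r,\varepsilon}).
\]
By \eqref{local}, the averages over $x$ of the two bounds converge to $\E h(w_o^{r,\varepsilon})$ and $\E h(f_o^{r,\varepsilon})$. For $\varepsilon\in(0,1)$, both of these tend to $\E h(m_o^\varepsilon)$ as $r\to\infty$, by Proposition~\ref{p:boundary}. We conclude by dominated convergence in \eqref{chainH}, since $I(\sigma;Y)=N\log2-H(\sigma\mid Y)$.
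\end{proof}

\section{The critical temperature of the spin glass}\label{s:glass}

This section proves \eqref{main2}. Let $(J_e)_{e\in E_n}$ be independent copies of a symmetric random variable $J$ with $0<\E|J|<\infty$. For $\beta>0$ define the free energy and its paramagnetic value by
\begin{align*}
F_n(\beta)&\coloneqq\frac1{N_n}\E\log\sum_{\tau\in\{\pm1\}^{V_n}}\exp\Big(\beta\sum_{e=xy}J_e\tau_x\tau_y\Big),\\
F^{\mathrm{para}}(\beta)&\coloneqq\log2+\tfrac12\,\E[\deg o]\;\E\log\cosh(\beta J).
\end{align*}

\begin{theorem}\label{t:glass}
Assume \eqref{A1} and \eqref{A2}.
\begin{itemize}
\item[\textup{(i)}] If $b\,\E\tanh^2(\beta J)\le1$, then $\lim_nF_n(\beta)=F^{\mathrm{para}}(\beta)$.
\item[\textup{(ii)}] If $b\,\E\tanh^2(\beta J)>1$, then $\limsup_nF_n(\beta)<F^{\mathrm{para}}(\beta)$.
\end{itemize}
\end{theorem}

We first restate the theorem in terms of relative entropy. Let $\P_n$ be the law of $Y$ in \eqref{model}, and let $\Q_n$ be the law under which the $Y_e$ are independent and symmetric with $|Y_e|\sim\nu$. Then
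\begin{equation}\label{L}
\frac{d\P_n}{d\Q_n}=L(Y)\coloneqq2^{-N}\sum_\tau\prod_{e=xy}(1+Y_e\tau_x\tau_y).
\end{equation}
If $\nu$ is the law of $\tanh(\beta|J|)$, then $p=\E\tanh^2(\beta J)$ and $(\tanh\beta J_e)_e$ has law $\Q_n$. Consequently
\begin{equation}\label{FasD}
F_n(\beta)=\log2+\frac{|E_n|}N\,\E\log\cosh(\beta J)-\frac{D(\Q_n\|\P_n)}N,
\end{equation}
and $|E_n|/N\to\frac12\E[\deg o]$. So we have to decide when $D(\Q_n\|\P_n)$ is of order $N$. The next lemma does this for the opposite relative entropy, which is the one accessible through revealed labels.

\begin{lemma}\label{l:KL}
Assume \eqref{A1} and \eqref{A2}, and let $\nu$ be any law on $[0,1)$ with $p>0$. If $pb\le1$, then $D(\P_n\|\Q_n)=o(N)$. If $pb>1$, then $\liminf_nD(\P_n\|\Q_n)/N>0$.
\end{lemma}

\begin{proof}
For $F\subseteq E_n$, let $L_F$ be the average of $\prod_{e=xy\in F}(1+Y_e\tau_x\tau_y)$ over all $\tau$ that agree with $\sigma$ on $S$. Put $\phi_\varepsilon(F)\coloneqq\E\log L_F$. Then $\phi_\varepsilon(\emptyset)=0$ and
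\begin{equation}\label{cost}
\phi_\varepsilon(E_n)=D(\P_n\|\Q_n)+I(\sigma_S;Y\mid S),\qquad0\le I(\sigma_S;Y\mid S)\le\varepsilon N.
\end{equation}
For $e=xy\notin F$, let $K\coloneqq\E[\sigma_x\sigma_y\mid Y_F,S,\sigma_S]$. Then $L_{F\cup\{e\}}/L_F=1+Y_eK$. Given $\theta_e$ and the conditioning variables, the sign of $Y_e$ has mean $\theta_eK$. Hence
\[
\phi_\varepsilon(F\cup\{e\})-\phi_\varepsilon(F)=\E\big[\log2-h(\theta_eK)\big].
\]
Write $K_e^{t,\varepsilon}$ for $K$ when $F=F_t\setminus\{e\}$, and put $\Gamma_n(t,\varepsilon)\coloneqq N^{-1}\sum_e\E(K_e^{t,\varepsilon})^2$. Since $u^2/2\le\log2-h(u)\le u^2$, formula \eqref{russo} yields
\begin{equation}\label{integral}
\frac p2\int_0^1\Gamma_n(t,\varepsilon)\,dt\le\frac{\phi_\varepsilon(E_n)}N\le p\int_0^1\Gamma_n(t,\varepsilon)\,dt .
\end{equation}
Observing only the edges of $F_t$ amounts to replacing $\nu$ by $t\nu+(1-t)\delta_0$, and so $p$ by $tp$. For the rest of the proof the local estimators refer to this law, and we write $q_t$ for the corresponding function $q$.

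Suppose that $B(x,r+1)$ is a tree and $e=xy$. After deleting $e$, the balls of radius $r$ around $x$ and $y$ are disjoint trees, which we call $\mathsf t_x$ and $\mathsf t_y$.

\emph{The case $pb\le1$.} Take $\varepsilon=0$, and condition in addition on all labels except those at levels smaller than $r$ in $\mathsf t_x$. This reveals $\sigma_y$. Since $Y_e$ is not observed, the conditional mean of $\sigma_x$ becomes the wired estimator of $\mathsf t_x$, which uses only part of the data defining $w_x^{r,0}$. Thus $\E(K_e^{t,0})^2\le\E(w_x^{r,0})^2$. By \eqref{local}, and then letting $r\to\infty$,
\[
\limsup_n\Gamma_n(t,0)\le\tfrac12\,\E\big[\deg(o)\,q_t(T)\big].
\]
For $t<1$ the right side vanishes by Proposition~\ref{p:tree}(i). As $\Gamma_n\le|E_n|/N$ is bounded, \eqref{cost} and \eqref{integral} give $D(\P_n\|\Q_n)=o(N)$.

\emph{The case $pb>1$.} Take $\varepsilon>0$, and condition only on the data in $\mathsf t_x$ and $\mathsf t_y$. The conditional mean of $\sigma_x\sigma_y$ is then the product of the free estimators of these two trees, and they are independent. So $\E(K_e^{t,\varepsilon})^2$ is at least the product of their second moments. Applying \eqref{local} and \eqref{freelower}, and letting $r\to\infty$, we obtain
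\[
\liminf_n\Gamma_n(t,\varepsilon)\ge\Gamma(t)\coloneqq\frac12\,\E\sum_{y\sim o}q_t(T_{o\to y})\,q_t(T_{y\to o}).
\]
The right side does not depend on $\varepsilon$. By \eqref{cost}, \eqref{integral} and Fatou's lemma, and then letting $\varepsilon\to0$,
\[
\liminf_n\frac{D(\P_n\|\Q_n)}N\ge\frac p2\int_0^1\Gamma(t)\,dt.
\]
Let $t\leq1$ satisfy $tpb>1$. By Proposition~\ref{p:tree}(ii) and (iii), with positive probability $T$ has an edge such that $q_t$ is positive on both of its sides. Being a local limit of finite graphs, $T$ is unimodular. Hence a property that some vertex has with positive probability is also held by the root with positive probability (\cite{AL}, Lemma~2.3). It follows that $\Gamma(t)>0$ for all such $t$, which completes the proof.
\end{proof}

The two relative entropies are now compared by a concentration argument that is standard in the study of planted models (see for instance \cite{CKPZ}).

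\begin{proof}[Proof of Theorem~\ref{t:glass}]
Assume first that $\nu$ is supported in $[0,a]$ for some $a<1$. Changing one $Y_e$ changes $X\coloneqq\log L(Y)$ by at most $\log\frac{1+a}{1-a}$. Under $\Q_n$ the $Y_e$ are independent. Under $\P_n$, the substitution $\tau\mapsto\sigma\tau$ in \eqref{L} shows that $X=\log L((\theta_e\xi_e)_e)$, again a function of independent variables. Since $|E_n|=O(N)$, McDiarmid's inequality provides $c>0$ such that, under either law and for all $s>0$,
\begin{equation}\label{conc}
\text{$X$ is within $sN$ of its mean with probability at least $1-2e^{-cs^2N}$.}
\end{equation}
The mean is $D(\P_n\|\Q_n)$ under $\P_n$ and $-D(\Q_n\|\P_n)$ under $\Q_n$.

Let $pb\le1$. By Lemma~\ref{l:KL} and \eqref{conc}, for every $\delta>0$ and $n$ large,
\[
\Q_n\big[|X|\le\delta N\big]\ge e^{-\delta N}\,\P_n\big[|X|\le\delta N\big]\ge\tfrac12e^{-\delta N}.
\]
If $D(\Q_n\|\P_n)\ge2sN$ for some $s>0$ and infinitely many $n$, this contradicts \eqref{conc} once $\delta<\min(s,cs^2)$. Hence $D(\Q_n\|\P_n)=o(N)$.

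Let $pb>1$. Then $D(\P_n\|\Q_n)\ge2sN$ for some $s>0$ and all large $n$. The event $\mathcal A\coloneqq\{X<sN\}$ satisfies $\P_n[\mathcal A]\le2e^{-cs^2N}$ by \eqref{conc}, and $\Q_n[\mathcal A]\ge1-e^{-sN}$ by Markov's inequality. The data processing inequality gives
\[
D(\Q_n\|\P_n)\ge\Q_n[\mathcal A]\log\frac1{\P_n[\mathcal A]}-\log2\ge(cs^2-o(1))N .
\]

For general $\nu$, put $Y_e^a\coloneqq Y_e\one_{\{|Y_e|\le a\}}$. This maps $\P_n$ and $\Q_n$ to the corresponding laws $\P_n^a$ and $\Q_n^a$ of a model with reliabilities in $[0,a]$. Its parameter $p^a$ increases to $p$ as $a\uparrow1$. If $pb>1$, choose $a$ with $p^ab>1$ and use $D(\Q_n\|\P_n)\ge D(\Q_n^a\|\P_n^a)$. If $pb\le1$, use the bound
\[
\big|D(\Q_n\|\P_n)-D(\Q_n^a\|\P_n^a)\big|\le|E_n|\int_{(a,1)}\log\frac1{1-\theta}\,d\nu(\theta),
\]
which follows from \eqref{L}. The integral tends to $0$ as $a\uparrow1$, because $-\log(1-\tanh u)\le2u$ for $u\ge0$ and $\E|J|<\infty$. In view of \eqref{FasD}, both parts of the theorem follow.
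\end{proof}

\section{Optimal recovery on expanders}\label{s:recovery}

It remains to prove \eqref{main3}. Let $\sigma'$ be a sample from the posterior, conditionally independent of $\sigma$ given $Y$, and let
\[
R_n\coloneqq(\sigma,\sigma').
\]
The configuration $(\sigma_x\sigma'_x)_x$ is a sample from the Ising model with couplings $\operatorname{artanh}(\theta_e\xi_e)$. Thus $R_n$ is also the magnetization of the random-bond Ising model on the Nishimori line \cite{Nis}.

For $\kappa\in(0,1]$, let $q^{(\kappa)}$ be the value of $\E q(T)$ when every reliability is multiplied by $\kappa$. By \eqref{recursion} and Lemma~\ref{l:channels}(i), it is non-decreasing in $\kappa$. Put
\[
q_+\coloneqq q^{(1)}=\E m_o^2,\qquad q_-\coloneqq\lim_{\kappa\uparrow1}q^{(\kappa)}.
\]
A monotone function has countably many jumps. So $q_-=q_+$ for all but countably many rescalings of a given $\nu$, and for $\nu=\delta_\theta$ with all but countably many $\theta$.

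\begin{theorem}\label{t:recovery}
Assume \eqref{A1}--\eqref{A3} and $\nu(\{0\})=0$. Then
\begin{equation}\label{sandwich}
q_-^2\le\liminf_n\E R_n^2\le\limsup_n\E R_n^2\le q_+^2 .
\end{equation}
If $pb<1$, then $\ov_n\to0$, and if $pb>1$, then $\liminf_n\ov_n>0$. If $q_-=q_+$, then
\begin{equation}\label{optimal}
|R_n|\to q_+\ \text{ in probability}\qquad\text{and}\qquad\ov_n\to\E|m_o|.
\end{equation}
\end{theorem}

The upper bounds come from conditioning on spheres and need no expansion (Lemma~\ref{l:upper}). For the lower bound, we compare $R_n^2$ with an average of two-point functions over pairs at bounded distance (Lemma~\ref{l:kernel}). With revealed labels, the free estimators bound these two-point functions from below. Lemma~\ref{l:split} and Proposition~\ref{p:remove} show that the revealed labels can be traded for a slightly smaller noise.

\begin{lemma}\label{l:upper}
Assume \eqref{A1}, fix $r\geq1$, and let $M\coloneqq(w_x^{r,0})_{x\in V_n}$. Then $\E(u,\sigma-M)^2\to0$, uniformly over random vectors $u\in[-1,1]^{V_n}$ that are conditionally independent of $\sigma$ given $Y$. Moreover $\|M\|^2\to\E(w_o^{r,0})^2$ in probability.
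\end{lemma}

\begin{proof}
Let $x$ and $y$ be at distance greater than $2r$. Condition on $u$, on $Y$, and on the labels outside $B(x,r-1)\cup B(y,r-1)$. By the Markov property, $\sigma_x$ and $\sigma_y$ are then independent with means $M_x$ and $M_y$. Hence $\E[u_xu_y(\sigma_x-M_x)(\sigma_y-M_y)]=0$, and the first claim follows from \eqref{far}. For such $x$ and $y$ the variables $M_x^2$ and $M_y^2$ are independent. So the variance of $\|M\|^2$ tends to zero by \eqref{far}, and its mean converges by \eqref{local}.
\end{proof}

The next lemma is the only place where expansion is used.

\begin{lemma}\label{l:kernel}
Assume \eqref{A2} and \eqref{A3}, and let $\delta>0$. There are integers $\Delta$ and $\ell$ with the following property. For $n$ large, there exist a spanning subgraph $G_n'$ of $G_n$ with degrees at most $\Delta$ and a symmetric stochastic matrix $W$ on $V_n$, vanishing on pairs at $G_n'$-distance greater than $\ell$, such that
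\begin{equation}\label{kernel}
0\le(u,Wu)-(u,\one)^2\le\delta\qquad\text{for all }u\in[-1,1]^{V_n}.
\end{equation}
\end{lemma}

\begin{proof}
Take $c$ from \eqref{A3} for $\eta=\delta/8$. By \eqref{A2} we can choose $\Delta$ so that at most $cN/2$ edges meet a vertex of degree greater than $\Delta$. Let $G_n'$ be obtained by deleting these edges, and let $\mathcal L$ be its Laplacian. The matrix $P\coloneqq\mathrm{Id}-\mathcal L/(2\Delta)$ is symmetric and stochastic, with spectrum in $[0,1]$. Put $\ell\coloneqq2k$, $W\coloneqq P^{2k}$ and $v\coloneqq P^ku$. The middle expression in \eqref{kernel} is the variance of $v$ under the uniform measure.

Since $\lambda^{2k}(1-\lambda)\le1/(2k)$ on $[0,1]$, the sum of $(v_x-v_y)^2$ over the edges of $G_n'$ is at most $\Delta N/k$. By the Cauchy--Schwarz inequality, the sum of $|v_x-v_y|$ is at most $\Delta N/\sqrt k$. The latter sum equals the integral over $s\in[-1,1]$ of the number of edges of $G_n'$ leaving $\{v>s\}$.

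Let $\mu(s)$ be the smaller of the densities of $\{v>s\}$ and $\{v\le s\}$. When $\mu(s)\ge\eta$, at least $cN/2$ edges of $G_n'$ leave $\{v>s\}$. So the set of such $s$ has measure at most $2\Delta/(c\sqrt k)$. If $\bar v$ is a median of $v$, the variance of $v$ is at most
\[
\frac2N\sum_x|v_x-\bar v|=2\int_{-1}^1\mu(s)\,ds\le4\eta+\frac{2\Delta}{c\sqrt k}.
\]
This is at most $\delta$ for $k$ large enough.
\end{proof}

\begin{lemma}\label{l:split}
Let $\nu(\{0\})=0$ and $\kappa\in(0,1)$. From $Y$ and independent auxiliary randomness one can construct
\[
Y_e'=\kappa\theta_e\xi_e'\sigma_x\sigma_y,\qquad Y_e''=(1-\kappa)\theta_e\xi_e''\sigma_x\sigma_y\qquad(e=xy),
\]
in such a way that, given $\sigma$ and $(\theta_e)_e$, all the signs $\xi_e',\xi_e''$ are independent, with means $\kappa\theta_e$ and $(1-\kappa)\theta_e$.
\end{lemma}

\begin{proof}
Fix an edge and write $\alpha=\kappa\theta_e$ and $\alpha'=(1-\kappa)\theta_e$. Two signs $\xi',\xi''$ are independent with means $\alpha,\alpha'$ exactly when their product $\pi$ has mean $\alpha\alpha'$ and
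\[
\E[\xi'\mid\pi]=\alpha_\pi\coloneqq\frac{\alpha+\pi\alpha'}{1+\pi\alpha\alpha'}.
\]
We have $|\alpha_\pi|\le\theta_e$. This is clear for $\pi=1$, and for $\pi=-1$ it follows from $|2\kappa-1|\le1-\kappa(1-\kappa)$. Knowing $\theta_e=|Y_e|$, draw a sign $\pi$ with mean $\alpha\alpha'$, and then a sign $\zeta$ with mean $\alpha_\pi/\theta_e$. Set $Y_e'\coloneqq\kappa\zeta Y_e$ and $Y_e''\coloneqq(1-\kappa)\pi\zeta Y_e$. Do this independently for each edge.
\end{proof}

We come to the main step. Write $K_{xy}\coloneqq\E[\sigma_x\sigma_y\mid Y]$ for the two-point function without revealed labels.

\begin{proposition}\label{p:remove}
Let $\nu(\{0\})=0$, $\kappa\in(0,1)$ and $\delta>0$, and let $\Delta,\ell,W$ be as in Lemma~\ref{l:kernel}. There is a constant $C$, independent of $n$, $r$ and $\varepsilon$, such that the free estimators $f_x=f_x^{r,\varepsilon}$ computed from $Y'$ satisfy
\begin{equation}\label{remove}
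\frac1N\sum_{x,y}W_{xy}\,\E K_{xy}^2\ge\frac1N\sum_{x,y}W_{xy}\,\E\big[2\sigma_xf_x\,\sigma_yf_y-f_x^2f_y^2\big]-4\delta-C\varepsilon .
\end{equation}
\end{proposition}

\begin{proof}
For $F\subseteq E_n$, let $\mathcal G_F$ be the $\sigma$-field generated by $Y'$, $S$ and $Y_F''$. It contains the positions of the revealed labels but not their values. For $e\notin F$ put
\[
i_e(F)\coloneqq I(\sigma_S;Y_e''\mid\mathcal G_F)\ge0.
\]
These are the increments of $\phi(F)\coloneqq I(\sigma_S;Y_F''\mid Y',S)$, and $\phi(E_n)\le H(\sigma_S\mid S)\le\varepsilon N$. By \eqref{russo} there is $s\in[\frac13,\frac23]$ such that $i_e\coloneqq\E\,i_e(F_s\setminus\{e\})$ satisfies
\begin{equation}\label{budget}
\sum_{e\in E_n}i_e\le3\varepsilon N.
\end{equation}

For each pair with $W_{xy}>0$, fix a shortest path $\gamma=\gamma(x,y)=\{e_1,\dots,e_j\}$ from $x$ to $y$ in $G_n'$, so that $0\le j\le\ell$. For $F$ disjoint from $\gamma$, the chain rule gives
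\[
I(\sigma_S;Y_\gamma''\mid\mathcal G_F)=\sum_{k=1}^ji_{e_k}\big(F\cup\{e_1,\dots,e_{k-1}\}\big).
\]
Take $F=F_s\setminus\gamma$. With probability at least $3^{-\ell}$, and independently of $F$, the set $F_s$ meets $\gamma\setminus\{e_k\}$ exactly in $\{e_1,\dots,e_{k-1}\}$. Writing $\E_F$ for the average over $F$, we deduce that
\begin{equation}\label{path}
\E_F\,I(\sigma_S;Y_\gamma''\mid\mathcal G_F)\le3^\ell\sum_{e\in\gamma}i_e .
\end{equation}

For fixed $F$, set
\[
A\coloneqq\E[\sigma_x\sigma_y\mid\mathcal G_F],\qquad A^+\coloneqq\E[\sigma_x\sigma_y\mid\mathcal G_F,\sigma_S].
\]
Consider the sign $\chi\coloneqq\prod_{e\in\gamma}\sign(Y_e'')$ and the factor $\vartheta\coloneqq\prod_{e\in\gamma}(1-\kappa)\theta_e$, which is a function of $Y'$. By Lemma~\ref{l:split}, $\E[\chi\mid\mathcal G_F,\sigma]=\vartheta\sigma_x\sigma_y$. Thus $\chi$ has conditional mean $\vartheta A$ given $\mathcal G_F$, and $\vartheta A^+$ given $\mathcal G_F$ and $\sigma_S$. Pinsker's inequality yields
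\begin{equation}\label{pinsker}
\E\big[\vartheta^2(A^+-A)^2\big]\le2I(\sigma_S;\chi\mid\mathcal G_F)\le2I(\sigma_S;Y_\gamma''\mid\mathcal G_F).
\end{equation}
Choose $a\in(0,1)$ with $\ell\,\nu([0,a))\le\delta$, and put $\vartheta_0\coloneqq((1-\kappa)a)^\ell$. Then $\vartheta\ge\vartheta_0$ outside an event of probability at most $\delta$, and \eqref{pinsker} implies
\begin{equation}\label{gap}
\E(A^+)^2-\E A^2=\E(A^+-A)^2\le4\delta+2\vartheta_0^{-2}I(\sigma_S;Y_\gamma''\mid\mathcal G_F).
\end{equation}

The $\sigma$-field $\mathcal G_F$ is obtained from $Y$ and independent randomness, so $\E A^2\le\E K_{xy}^2$. The product $f_xf_y$ is measurable with respect to $\mathcal G_F$ and $\sigma_S$, so expanding $\E(A^+-f_xf_y)^2\ge0$ gives $\E(A^+)^2\ge\E[2\sigma_x\sigma_yf_xf_y-f_x^2f_y^2]$. We insert both bounds into \eqref{gap} and average over $F$ using \eqref{path}. The result is
\[
\E K_{xy}^2\ge\E\big[2\sigma_xf_x\,\sigma_yf_y-f_x^2f_y^2\big]-4\delta-2\cdot3^\ell\vartheta_0^{-2}\sum_{e\in\gamma(x,y)}i_e .
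\]
Multiply by $W_{xy}/N$ and sum over $x$ and $y$. A given edge can lie on $\gamma(x,y)$ for at most $2(\Delta+1)^\ell$ vertices $x$, and $\sum_yW_{xy}=1$. By \eqref{budget} we obtain \eqref{remove} with $C=12\cdot3^\ell(\Delta+1)^\ell\vartheta_0^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:recovery}]
\emph{The lower bound in \eqref{sandwich}.} Fix $\kappa,\delta,\varepsilon\in(0,1)$ and $r\geq1$. The vector $u_x=\sigma_x\sigma_x'$ satisfies $\E[u_xu_y]=\E K_{xy}^2$. So \eqref{kernel} gives
\begin{equation}\label{RW}
\E R_n^2\ge\frac1N\sum_{x,y}W_{xy}\,\E K_{xy}^2-\delta .
\end{equation}
Let $f$ be as in Proposition~\ref{p:remove}. Let $\hat q$ be the second moment of $f_o^{r,\varepsilon}$ on $T$ with reliabilities $\kappa\theta_e$. By \eqref{local}, $\E(\sigma,f)=\E\|f\|^2\to\hat q$. By \eqref{far} and independence, the variance of $\|f\|^2$ tends to zero. We apply the left inequality of \eqref{kernel} to $(\sigma_xf_x)_x$ and the right one to $(f_x^2)_x$. This shows that the sum on the right of \eqref{remove} is at least
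\[
2\,\E(\sigma,f)^2-\E\|f\|^4-\delta\ge\hat q^2-\delta-o(1).
\]
Together with \eqref{RW} and \eqref{freelower}, we get
\[
\liminf_n\E R_n^2\ge\hat q^2-6\delta-C\varepsilon,\qquad\hat q\ge q^{(\kappa)}-2(1-\varepsilon)^{r+1}.
\]
Now let $r\to\infty$, $\varepsilon\to0$, $\delta\to0$ and $\kappa\uparrow1$, in this order.

\emph{The upper bounds.} Fix $r$ and let $M$ be as in Lemma~\ref{l:upper}. Let $M'$ be the same function of $(Y,\sigma')$ as $M$ is of $(Y,\sigma)$, and put $\bar q_r\coloneqq\E(w_o^{r,0})^2$. We apply Lemma~\ref{l:upper} with $u=\sigma'$, and then with $u=M$ and the roles of $\sigma$ and $\sigma'$ exchanged. This gives, in probability,
\begin{equation}\label{RM}
R_n-(M,M')\to0,\q\|M\|^2\to\bar q_r,\qquad\|M'\|^2\to\bar q_r .
\end{equation}
Since $|(M,M')|\le\|M\|\,\|M'\|$ and $\bar q_r\downarrow q_+$, it follows that
\begin{equation}\label{Rupper}
\max(|R_n|-q_+,0)\to0\quad\text{in probability.}
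\end{equation}
This completes the proof of \eqref{sandwich}. By the same lemma, uniformly over estimators,
\[
\E|(\hat\sigma,\sigma)|\le\E(\one,|M|)+o(1)=\E|w_o^{r,0}|+o(1).
\]
Letting $r\to\infty$ gives $\limsup_n\ov_n\le\E|m_o|$.

\emph{The threshold.} If $pb<1$, then $m_o=0$ by Proposition~\ref{p:tree}(i), and so $\ov_n\to0$. Multiplying the reliabilities by $\kappa$ replaces $p$ by $\kappa^2p$. So if $pb>1$, then $q_->0$ by Proposition~\ref{p:tree}(ii). Using $\sigma'$ as a randomized estimator, we find $\liminf_n\ov_n\ge\liminf_n\E R_n^2>0$.

\emph{Proof of \eqref{optimal}.} If $q_-=q_+$, then $\E R_n^2\to q_+^2$. With \eqref{Rupper} this shows that $|R_n|\to q_+$ in probability. By \eqref{RM},
\[
\min_\pm\|M\pm M'\|^2\to2(\bar q_r-q_+)\quad\text{in probability.}
\]
Consider the randomized estimator $\hat\sigma\coloneqq\sign(M')$, with $\sign(0)=1$. It satisfies $|(\hat\sigma,M)|\ge(\one,|M'|)-\min_\pm\|M\pm M'\|$. By Lemma~\ref{l:upper},
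\[
\liminf_n\ov_n\ge\E|w_o^{r,0}|-\sqrt{2(\bar q_r-q_+)},
\]
and the right side tends to $\E|m_o|$ as $r\to\infty$.
\end{proof}

\begin{remark}\label{r:regular}
If $T$ is the $d$-regular tree, $d\ge3$, and $\nu=\delta_\theta$, then $q_-=q_+$, and hence \eqref{optimal} holds, for every $\theta\in(0,1)$. Indeed, for $(d-1)\theta^2\le1$ one has $q_+=0$ by \cite{BRZ}. For $(d-1)\theta^2>1$, we use the theorem of \cite{YP} that the equation in law $a=(\theta a_1)\circledast\dots\circledast(\theta a_{d-1})$, with $a_i$ independent copies of $a$, has at most one non-zero solution. The law of $|m_o|$ on the $(d-1)$-ary tree is such a solution. So is every weak limit point of the corresponding laws for $\kappa\theta$ as $\kappa\uparrow1$. These laws therefore converge to the one for $\theta$, and one more step of \eqref{recursion} at the root gives $q_-=q_+$.
\end{remark}

\begin{remark}
We end with three questions that this article does not answer. First, Theorem~\ref{t:glass} identifies the critical temperature but not the free energy below it. We do not know whether $F_n(\beta)$ converges there to a limit depending only on $T$. Second, the estimator attaining \eqref{optimal} uses a sample from the posterior, and we have no polynomial-time algorithm that reaches the threshold under \eqref{A1}--\eqref{A3} alone. Third, the proofs of \eqref{entropy} and \eqref{sandwich} rely on the limit being a tree only through Proposition~\ref{p:boundary}. If the free and wired estimators have the same limit on every unimodular graph when $\varepsilon>0$, then both statements hold for arbitrary local limits.
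\end{remark}

\end{document}
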